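\documentclass[11pt, reqno]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\setlist[enumerate]{label={\textup{(\arabic*)}},topsep=4pt,itemsep=2pt}

\newcommand{\kk}{\Bbbk}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\NK}{\mathrm{NK}}
\newcommand{\nil}{\mathrm{nil}}
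\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cT}{\mathscr{T}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Projective modules and K-theory of two-dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely generated projective modules are stably free over every associative algebra whose relation bimodule is free on the defining relations. Such an algebra has no negative K-groups, and its K-theory is homotopy invariant in all degrees. No coherence or finiteness hypothesis is needed. As applications, we compute the K-theory of all connected graded algebras of global dimension at most two, find generators for the Grothendieck group of a one-relator algebra with separable eigenring, and show that affine curves of positive genus have no aspherical noncommutative presentation.
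\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The algebraic K-theory of a polynomial ring over a field $\kk$ is as small as it can be. Finitely generated projective modules are stably free, the negative K-groups vanish, and adjoining further variables changes nothing. The same holds for free algebras~\cite{Gersten} and for noetherian connected graded algebras of finite global dimension~\cite{Quillen}. For group rings of torsion-free groups, these three properties are among the predictions of the Farrell--Jones conjecture.

Free algebras are the one-dimensional objects of combinatorial algebra. The two-dimensional ones are those with an \emph{aspherical} presentation: a presentation $B=F/I$, with $F$ free, such that $I/I^2$ is a free $B$-bimodule on the given relations. This class contains
\begin{itemize}
\item all connected graded algebras of global dimension at most two;
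\item all algebras defined by relations whose leading words do not overlap; and
\item all algebras with one irreducible relation over an algebraically closed field.
\end{itemize}
We study the following form of Serre's problem.

\begin{question}\label{question}
Let $B$ be an algebra with an aspherical presentation. Is every finitely generated projective $B$-module stably free? Do the negative K-groups of $B$ vanish, and is its K-theory homotopy invariant?
\end{question}

The classical methods for such questions, due to Quillen~\cite{Quillen} and Waldhausen~\cite{Waldhausen}, need either a coherent ring or an inductive decomposition along coherent subrings. A general two-dimensional algebra comes with no such decomposition, and coherence already fails for the quadratic algebra
\begin{equation}\label{eq:noncoherent}
\kk\langle x,y,z,w\rangle/(zy-wz,\ zx),
\end{equation}
see~\cite[Introduction]{Piontkovski}. Even for a single relation, coherence is a difficult matter: it was conjectured in the graded case in~\cite{Piontkovski}, and for group algebras of one-relator groups in characteristic zero it is a recent theorem~\cite{JL}. To our knowledge, Question~\ref{question} has not been answered for any of the three classes above. We answer it affirmatively in general.

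\subsection{Aspherical presentations}

To cover reducible relations, we allow each relation to carry some symmetry. Let $F=\kk\langle X\rangle$ be the free algebra on a set $X$. The \emph{eigenring} of an element $f\in F\setminus\kk$ is the algebra
\[
E(f)=\{\,g\in F \mid fg\in Ff\,\}/Ff .
\]
It acts on $F/Ff$ by right multiplication. If $I\subset F$ is an ideal containing $f$, then $E(f)$ also acts on $Ff/If$ by right multiplication, and there is a natural homomorphism $E(f)\to F/I$.

\begin{definition}\label{def:aspherical}
A \emph{presentation} of an algebra $B$ consists of a set $X$, a family $(f_y)_{y\in Y}$ of elements of $F\setminus\kk$, finite-dimensional separable subalgebras $E_y\subset E(f_y)$, and an isomorphism $B\cong F/I$, where $I$ is the ideal generated by the $f_y$. It is \emph{plain} if $E_y=\kk$ for all $y$. It is \emph{aspherical} if the surjection
\begin{equation}\label{eq:mu}
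\mu\colon\bigoplus_{y\in Y}\,(Ff_y/If_y)\otimes_{E_y}B\longrightarrow I/I^2
\end{equation}
given by multiplication is an isomorphism.
\end{definition}

The sets $X$ and $Y$ may be infinite. Since $Ff_y/If_y\cong B$ as a left module, a plain presentation is aspherical exactly when $I/I^2$ is free on the $f_y$, as in Question~\ref{question}.

\begin{theorem}\label{main}
Let $B$ be an algebra with an aspherical presentation, let $R$ be a regular noetherian $\kk$-algebra, and put $B_R=R\otimes B$.
\begin{enumerate}
\item\label{main-0} The group $\rK_0(B_R)$ is generated by the images of $\rK_0(R)$ and of the groups $\rK_0(R\otimes E_y)$. In particular, if the presentation is plain, then every finitely generated projective $B$-module is stably free.
\item\label{main-neg} We have $\rK_n(B_R)=0$ for all $n<0$.
\item\label{main-reg} The map $\rK_n(B_R)\to\rK_n(B_R[t_1,\dots,t_m])$ is an isomorphism for all $n\in\bZ$ and $m\geq0$.
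\end{enumerate}
\end{theorem}

The proof does not look for an abelian category of finitely presented $B$-modules, since there may be none. We write $B$ as a localization of a linear category $\Lambda$ with noetherian module category. Asphericity then gives an exact sequence
\[
\cK\longrightarrow\Perf(\Lambda)\longrightarrow\Perf(B),
\]
and the localization functor has cohomological amplitude in $[-2,0]$. The key point is that the \emph{kernel} $\cK$ has a bounded t-structure (Theorem~\ref{thm:t-structure}). Such a category has $\rK_{-1}=0$ by~\cite{AGH}, which gives parts~\ref{main-0} and~\ref{main-neg}. Part~\ref{main-reg} follows from d\'evissage in its heart.

\begin{remark}
Several ingredients come from earlier work. The category $\Lambda$ is a variant of a construction of Neeman, Ranicki and Schofield~\cite{NRS}, and the K-theory of such localizations was studied in~\cite{NR}. For localizations of hereditary algebras, results on the surjectivity of the map on $\rK_0$ go back to Schofield~\cite{Schofield}. The t-structure on $\cK$ uses two observations of Kuznetsov, Liu and Perry~\cite[Proposition~5.5 and Lemma~4.7]{KLP}: a suitable tilt lowers the amplitude of an idempotent functor by one, and a t-structure restricts to the kernel of a projection of amplitude one. We include the short argument in the form needed here. That bounded t-structures lead to homotopy invariance is also known in general; see~\cite{BL,Efimov}.
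\end{remark}

\subsection{Applications}

\subsubsection*{Graded algebras}
If $B$ is a connected graded algebra of global dimension at most two, then $\rK_n(R)\cong\rK_n(R\otimes B)$ for all $n$ (Theorem~\ref{thm:graded}). Thus, in this dimension, Quillen's theorem holds with no noetherian or coherence hypothesis on $B$. In particular it holds for~\eqref{eq:noncoherent}.

\subsubsection*{One-relator algebras}
By a theorem of Dicks~\cite{Dicks}, Theorem~\ref{main} applies to $F/FfF$ whenever $E(f)$ is separable. Over a perfect field this includes every irreducible $f$, and then all finitely generated projective modules are stably free (Theorem~\ref{thm:one-relator}).

\subsubsection*{Obstructions to asphericity}
The coordinate ring of a smooth affine curve of positive genus has Hochschild dimension one. We show that it has no aspherical presentation, not even an infinite one (Corollary~\ref{cor:curves}). So the hypothesis of Theorem~\ref{main} cannot be weakened to a bound on the Hochschild dimension.

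\subsection{Further directions}
We do not treat relations whose eigenring is not separable. Part~\ref{main-reg} of Theorem~\ref{main} fails for them, as $\kk[x]/(x^2)$ shows, but we do not know whether parts~\ref{main-0} and~\ref{main-neg} hold for all one-relator algebras. Nor do we compute the positive K-groups of ungraded algebras, which can be larger than those of $\kk$ (Example~\ref{ex:limits}). That would require a description of the heart of $\cK$.

\subsection{Organization of the paper}
In \S\ref{sec:prelim} we collect the results on K-theory and tilting that we use. In \S\ref{sec:localization} we turn a presentation into a localization, and in \S\ref{sec:t} we construct the t-structure on its kernel. Theorem~\ref{main} is proved in \S\ref{sec:proof}, and the applications are in \S\ref{sec:applications}.

\subsection{Conventions}
Algebras are associative and unital over a fixed field $\kk$, and $\otimes$ means $\otimes_\kk$. Modules are left modules unless stated otherwise. A ring is \emph{regular noetherian} if it is left noetherian and its finitely generated modules have finite projective dimension. Derived categories carry their usual stable $\infty$-categorical enhancements, and complexes are graded cohomologically. K-theory is nonconnective, and $\NK_n(A)=\coker(\rK_n(A)\to\rK_n(A[t]))$.

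\section{Preliminaries}\label{sec:prelim}

\subsection{K-theory}

We write $\cD^c$ for the subcategory of compact objects of $\cD$.

\begin{theorem}[{\cite[Theorem~2.1]{Neeman}, \cite[\S9]{BGT}}]\label{thm:localization}
Let $\lambda\colon\cD\to\cD'$ be an exact functor between compactly generated stable $\infty$-categories. Assume that $\lambda$ has a fully faithful right adjoint which preserves direct sums, and that $\ker\lambda$ is generated, as a localizing subcategory, by compact objects of $\cD$. Put $\cK=\cD^c\cap\ker\lambda$. Then $(\cD')^c$ is the idempotent completion of $\cD^c/\cK$, and there is a natural long exact sequence
\[
\cdots\to\rK_n(\cK)\to\rK_n(\cD^c)\to\rK_n((\cD')^c)\to\rK_{n-1}(\cK)\to\cdots\qquad(n\in\bZ).
\]
\end{theorem}

\begin{theorem}\label{thm:heart}
Let $\cC$ be a small stable $\infty$-category with a bounded t-structure.
\begin{enumerate}
\item\label{barwick} \textup{(Barwick~\cite{Barwick})} The natural map $\rK_n(\cC^\heartsuit)\to\rK_n(\cC)$ is an isomorphism for $n\geq0$.
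\item\label{agh} \textup{(Antieau--Gepner--Heller~\cite[Theorem~1.1]{AGH})} We have $\rK_{-1}(\cC)=0$.
\end{enumerate}
\end{theorem}

Neither statement requires the heart to be noetherian.

For a ring $A$, let $\Perf^{\nil}(A[t])$ be the category of perfect $A[t]$-complexes that become acyclic when $t$ is inverted. Let $i_*\colon\Perf(A)\to\Perf^{\nil}(A[t])$ be the functor that lets $t$ act by zero. The following facts are classical; see~\cite[II.7, III.3--4, V.7--8]{Weibel}.

\begin{theorem}\label{thm:rings}
Let $A$ be a ring.
\begin{enumerate}
\item\label{bass} For all $n\in\bZ$, the group $\rK_{n-1}(A)$ is a retract of $\rK_n(A[t^{\pm1}])$, naturally in $A$. The same therefore holds for $\NK$.
\item\label{regular} If $A$ is regular noetherian, then so are $A[t]$ and $A[t^{\pm1}]$, and $\rK_n(A)=0$ for $n<0$.
\item\label{nil} For $n\geq0$, the cokernel of $i_*\colon\rK_n(A)\to\rK_n(\Perf^{\nil}(A[t]))$ is isomorphic to $\NK_{n+1}(A)$.
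\end{enumerate}
\end{theorem}

\subsection{Torsion pairs}

In a module category, any class $\cF$ closed under submodules, extensions and products is the torsion-free class of a torsion pair $(\cT,\cF)$~\cite{Dickson}. By~\cite[Proposition~I.2.1]{HRS}, a torsion pair defines a t-structure $\tau$ on the derived category $\rD$, with
\begin{equation}\label{eq:tilt}
\begin{aligned}
{}^\tau\rD^{\leq0}&=\{\,M\in\rD^{\leq1}\mid\rH^1(M)\in\cT\,\},\\
{}^\tau\rD^{\geq0}&=\{\,M\in\rD^{\geq0}\mid\rH^0(M)\in\cF\,\}.
\end{aligned}
\end{equation}
Symbols without a superscript $\tau$ refer to the standard t-structure. The nonzero cohomology modules of $\tau^{\leq0}M$ are among the $\rH^n(M)$ with $n\leq0$ and the torsion submodule of $\rH^1(M)$.

\section{Presentations as localizations}\label{sec:localization}

From here through \S\ref{sec:proof} we work in the following setting.

\begin{setup}
We fix an algebra $B=F/I$ with an aspherical presentation $(X,(f_y,E_y)_{y\in Y})$, and a regular noetherian $\kk$-algebra $R$. We write $U_y=F/Ff_y$, an $(F,E_y)$-bimodule, and $u_y\in U_y$ for the class of $1$.
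\end{setup}

\subsection{The generators}

Let $\Gamma$ be the $\kk$-linear path category of the quiver with vertex set $\{v\}\sqcup X$ and with two arrows $\alpha_x,\beta_x\colon x\to v$ for each $x\in X$. A $\Gamma$-module is a covariant linear functor $M$ from $\Gamma$ to vector spaces. To such a functor we attach the complex of free $F$-modules
\[
L(M)=\Big[\bigoplus_{x\in X}F\otimes M_x\longrightarrow F\otimes M_v\Big],
\qquad a\otimes m\longmapsto a\otimes\beta_xm-ax\otimes\alpha_xm,
\]
placed in degrees $-1$ and $0$.

We regard an $F$-module $N$ as a $\Gamma$-module by putting $N$ at every vertex, with $\alpha_x$ acting as the identity and $\beta_x$ acting as $x$. Then $L(N)$ is the standard free resolution of $N$. For every $\Gamma$-module $M$, the definition of $L$ gives
\begin{equation}\label{eq:adjunction}
\Hom_\Gamma(M,N)=\Hom_F(\rH^0L(M),N).
\end{equation}

\begin{lemma}\label{lem:finite-model}
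For each $y\in Y$ there is an $E_y$-stable $\Gamma$-submodule $M^y\subset U_y$ of finite total dimension such that $u_y\in M^y_v$ and $L(M^y)\to L(U_y)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We drop the index $y$. For a finite subset $X'\subset X$, let $F_n$ be the span of the words of length at most $n$ in $X'$. Choose $X'$ and $n$ so that $F_n$ contains $f$ and a representative of every element of $E$. Set
\[
M_v=F_{n+1}uE,\qquad M_x=F_nuE\ \ (x\in X'),\qquad M_x=0\ \ (x\notin X').
\]
Since $L(M)$ is a subcomplex of $L(U)$, its differential is injective.

Let $w$ be a word of length at most $n+1$ in $X'$, and let $e\in E$. By induction on the length of $w$, we have $1\otimes wue=w\otimes ue$ in $\rH^0L(M)$. Now $ue=gu$ for some $g\in F_n$, so $1\otimes ue=g\otimes u$. Hence $\rH^0L(M)$ is generated by $1\otimes u$. Moreover, $f\otimes u=1\otimes fu=0$. It follows that the map $\rH^0L(M)\to U=F/Ff$, which sends $1\otimes u$ to $u$, is bijective.
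\end{proof}

\subsection{The relations}

Let $\Lambda$ be the linear category obtained from $\Gamma$ by adding an object for each $y\in Y$, with
\[
\End(y)=E_y,\qquad\Hom(y,o)=M^y_o\quad\text{for }o\in\Gamma,
\]
and no other new morphisms. Composition is given by the actions of $\Gamma$ and $E_y$ on $M^y$. In particular, $u_y$ is a morphism $y\to v$.

A $\Lambda_R$-module is a covariant linear functor from $\Lambda$ to $R$-modules. Put $P_o=\Hom(o,-)$. The modules $R\otimes P_o$ are projective generators, and we write $\Perf(\Lambda_R)=\rD(\Lambda_R)^c$.

\begin{lemma}\label{lem:regular}
Finitely generated $\Lambda_R$-modules are noetherian. Each of them has a finite resolution by finite direct sums of modules $P_o\otimes_{\End(o)}Q$, with $Q$ finitely generated and projective over $R\otimes\End(o)$. In particular, $\Perf(\Lambda_R)$ consists of the bounded complexes with finitely generated cohomology.
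\end{lemma}

\begin{proof}
Every $P_o$ has finite total dimension. So $M$ is finitely generated if and only if $\bigoplus_oM_o$ is finitely generated over $R$, which proves the first claim.

Order the objects in three levels: $v$, then $X$, then $Y$. A finitely generated module has a finite filtration whose factors are each supported at one object $o$. The ring $R\otimes\End(o)$ is regular noetherian, because $\End(o)$ is separable. By the horseshoe lemma, it is therefore enough to resolve a projective $R\otimes\End(o)$-module $Q$ placed at $o$. This is a quotient of $P_o\otimes_{\End(o)}Q$ by a finitely generated submodule supported on lower levels, and we conclude by induction on the level.
\end{proof}

View $B$ as a category with one object. There is a functor $\pi\colon\Lambda\to B$ that sends $\alpha_x$ to $1$ and $\beta_x$ to $x$, and that is induced by the projection $U_y\to B$ on morphisms out of $y$. Restriction along $\pi$ is an exact functor $\rho$ from $B_R$-modules to $\Lambda_R$-modules. Its left adjoint $\pi_!$ sends each $R\otimes P_o$ to $B_R$. Let
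\[
\Sigma=\{\alpha_x\mid x\in X\}\cup\{u_y\mid y\in Y\}.
\]
The functor $\pi$ sends every element of $\Sigma$ to $1$.

\begin{lemma}\label{lem:local}
A $\Lambda_R$-module is isomorphic to $\rho(N)$ for some $B_R$-module $N$ if and only if every element of $\Sigma$ acts on it bijectively.
\end{lemma}

\begin{proof}
Suppose that $\Sigma$ acts bijectively on $M$. Make $N=M_v$ an $F$-module by letting $x$ act as $\beta_x\alpha_x^{-1}$. Then the $\alpha_x$ identify $M|_\Gamma$ with $N$.

An element $m\in M_y$ defines a morphism $M^y\to M|_\Gamma$. By~\eqref{eq:adjunction} and Lemma~\ref{lem:finite-model}, it extends to an $F$-linear map $U_y\to N$ with $u_y\mapsto u_ym$. As $u_y\colon M_y\to N$ is onto, we get $f_yN=0$, so $N$ is a $B_R$-module. We also see that, after identifying $M_y$ with $N$ by $u_y$, every morphism $\varphi\colon y\to o$ with $o\in\Gamma$ acts as $\pi(\varphi)$. Applying this to $\varphi=u_ye$ shows the same for $e\in E_y$. Hence $M\cong\rho(N)$. The converse is clear.
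\end{proof}

\subsection{The localization functor}

By Lemma~\ref{lem:finite-model}, we have isomorphisms of $(B,E_y)$-bimodules
\[
Z_y\coloneqq\rH^{-1}\big(B\otimes_FL(M^y)\big)\cong\Tor_1^F(B,U_y)\cong Ff_y/If_y ,
\]
and $Z_y$ is a sub-bimodule of $\bigoplus_xB\otimes M^y_x$. For a $\Lambda_R$-module $M$, define a complex of $B_R$-modules in degrees $-2,-1,0$ by
\begin{equation}\label{eq:C}
C(M)=\Big[\bigoplus_{y\in Y}Z_y\otimes_{E_y}M_y\xrightarrow{\ d_2\ }\bigoplus_{x\in X}B\otimes M_x\xrightarrow{\ d_1\ }B\otimes M_v\Big].
\end{equation}
Here $d_1$ is the differential of $B\otimes_FL(M|_\Gamma)$, and $d_2$ is induced by the action maps $M^y_x\otimes_{E_y}M_y\to M_x$. These maps form a morphism of $\Gamma$-modules, so $d_1d_2=0$. The functor $C$ preserves direct sums, and it is exact because the algebras $E_y$ are semisimple.

\begin{proposition}\label{prop:localization}
Let $\lambda\colon\rD(\Lambda_R)\to\rD(B_R)$ be the left derived functor of $\pi_!$, so that $\lambda$ is left adjoint to $\rho$.
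\begin{enumerate}
\item\label{loc-C} The functor $\lambda$ is computed by the total complex of $C$. In particular, it has cohomological amplitude in $[-2,0]$.
\item\label{loc-ff} The functor $\rho\colon\rD(B_R)\to\rD(\Lambda_R)$ is fully faithful.
\item\label{loc-ker} For $\sigma\colon o\to v$ in $\Sigma$, put $K_\sigma=\cone(R\otimes P_v\to R\otimes P_o)$. The essential image of $\rho$ is the right orthogonal of the $K_\sigma$ and their shifts, and $\ker\lambda$ is the localizing subcategory generated by the $K_\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{loc-C} The natural map $B\otimes M_v\to\pi_!M$ kills the image of $d_1$, so it defines a morphism $C(M)\to\pi_!M$. It suffices to show that this is a quasi-isomorphism for projective $M$. For this we may take $R=\kk$ and $M=P_o$.

We have $C(P_v)=B$. The complex $C(P_x)$ is the split injection $B\to B\otimes\alpha_x\oplus B\otimes\beta_x$ given by $b\mapsto b\otimes\beta_x-bx\otimes\alpha_x$, whose cokernel is $B$. Finally, $C(P_y)$ is the complex $B\otimes_FL(M^y)$ with the kernel $Z_y$ of its differential added in degree $-2$. Its only cohomology is $B\otimes_FU_y=B$. In each case the map to $\pi_!P_o=B$ induces these identifications.

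\ref{loc-ff} First take $R=\kk$ and consider $C(\rho B)$. Its last two terms form $B\otimes_FL(B)$, so
\[
\coker d_1=B\qquad\text{and}\qquad\ker d_1=\Tor_1^F(B,B)=I/I^2 .
\]
For $b\in B$, the map $z\mapsto d_2(z\otimes b)$ on $Z_y$ is induced on $\Tor_1^F(B,-)$ by the homomorphism $U_y\to B$ with $u_y\mapsto b$. So it is the natural map $Ff_y/If_y\to I/I^2$ followed by right multiplication by $b$. In other words, $d_2$ is the map $\mu$ of~\eqref{eq:mu}.

By asphericity, the augmented complex $C(\rho B)\to B$ is exact. It is a bounded complex of projective right $B$-modules, so it stays exact after applying $-\otimes_BN$. Since $C(\rho N)=C(\rho B)\otimes_BN$, the counit $\lambda\rho(N)\to N$ is an isomorphism for every complex $N$ of $B_R$-modules.

\ref{loc-ker} The complex $\RHom(K_\sigma,M)$ is the fiber of $\sigma\colon M_o\to M_v$. By Lemma~\ref{lem:local}, an object $M$ is thus right orthogonal to the shifts of all $K_\sigma$ if and only if each $\rH^n(M)$ has the form $\rho(N)$. In that case the unit $M\to\rho\lambda(M)$ is an isomorphism. Indeed, this holds for modules by~\ref{loc-ff}, hence for bounded complexes, and hence for all complexes because $\rho\lambda$ has finite amplitude. This proves the first claim.

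We have $\lambda(K_\sigma)=0$ because $\pi(\sigma)=1$. Conversely, let $M\in\ker\lambda$. As the $K_\sigma$ are compact, there is a triangle $M'\to M\to M''$ with $M'$ in the localizing subcategory that they generate and $M''$ in its right orthogonal. Then $M''\cong\rho\lambda(M'')=0$.
\end{proof}

We set
\[
\cK_R=\Perf(\Lambda_R)\cap\ker\lambda .
\]
Theorem~\ref{thm:localization} now gives a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\rK_n(\cK_R)\to\rK_n(\Perf(\Lambda_R))\to\rK_n(B_R)\to\rK_{n-1}(\cK_R)\to\cdots .
\end{equation}

\section{A t-structure on the kernel}\label{sec:t}

Write $\rD=\rD(\Lambda_R)$ and $\Phi=\rho\lambda\colon\rD\to\rD$. By Proposition~\ref{prop:localization}, we have $\Phi(\rD^{\geq0})\subset\rD^{\geq-2}$ and $\ker\Phi=\ker\lambda$, and $\Phi$ takes the unit $M\to\Phi(M)$ to an isomorphism.

\subsection{The tilted t-structure}

Let $\cF$ be the class of $\Lambda_\kk$-modules $M$ for which the map $d_2$ in~\eqref{eq:C} is injective.

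\begin{lemma}\label{lem:torsion}
The class $\cF$ is closed under submodules, extensions and products.
\end{lemma}

\begin{proof}
The functor $M\mapsto\ker d_2=\rH^{-2}C(M)$ is left exact, which gives the first two claims. Let $M=\prod_iM^{(i)}$ with $M^{(i)}\in\cF$. Each $Z_y$ is a projective right $E_y$-module, so the natural map
\[
\bigoplus_yZ_y\otimes_{E_y}M_y\longrightarrow\prod_i\bigoplus_yZ_y\otimes_{E_y}M^{(i)}_y
\]
is injective. An element of $\ker d_2$ maps to zero in every factor, so it is zero.
\end{proof}

Thus $\cF$ is part of a torsion pair $(\cT,\cF)$ on $\Lambda_\kk$-modules. The torsion submodule is functorial. For a $\Lambda_R$-module it is therefore stable under $R$, and we obtain a torsion pair on $\Lambda_R$-modules by imposing the conditions $\cT$ and $\cF$ on the underlying $\Lambda_\kk$-module. Let $\tau$ be the resulting t-structure~\eqref{eq:tilt} on $\rD$. By construction, restriction of scalars along any homomorphism of coefficient algebras is t-exact for $\tau$.

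\begin{lemma}\label{lem:coaisle}
We have ${}^\tau\rD^{\geq0}=\{\,M\in\rD^{\geq0}\mid\Phi(M)\in\rD^{\geq-1}\,\}$.
\end{lemma}

\begin{proof}
For $M\in\rD^{\geq0}$ there is a triangle $\rH^0(M)\to M\to M'$ with $M'\in\rD^{\geq1}$. Since $\Phi(M')\in\rD^{\geq-1}$, we get
\[
\rH^{-2}\Phi(M)\cong\rH^{-2}\Phi(\rH^0(M))=\rho\big(\rH^{-2}C(\rH^0(M))\big).
\]
This vanishes if and only if $\rH^0(M)\in\cF$.
\end{proof}

\subsection{Restriction to the kernel}

\begin{theorem}\label{thm:t-structure}
The t-structure $\tau$ restricts to bounded t-structures on $\Perf(\Lambda_R)$ and on $\cK_R$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:regular}, the torsion submodule of a finitely generated module is finitely generated. Hence the truncation functors of $\tau$ preserve $\Perf(\Lambda_R)$, and the restricted t-structure is bounded.

It remains to show that they preserve $\ker\Phi$. Let $\Phi(M)=0$, and consider the triangle $M'\to M\to M''$ with $M'\in{}^\tau\rD^{\leq0}$ and $M''\in{}^\tau\rD^{\geq1}$. Lemma~\ref{lem:coaisle} gives $\Phi(M'')\in\rD^{\geq0}$, so
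\[
\Phi(M')\cong\Phi(M'')[-1]\in\rD^{\geq1}.
\]
Also $\Phi(\Phi(M'))\cong\Phi(M')$ lies in $\rD^{\geq0}$. Applying Lemma~\ref{lem:coaisle} again, now to $\Phi(M')[1]$, we find that $\Phi(M')\in{}^\tau\rD^{\geq1}$. The unit $M'\to\Phi(M')$ is therefore zero. But $\Phi$ takes it to an isomorphism, so $\Phi(M')=0$. It follows that $\Phi(M'')=0$ as well.
\end{proof}

\section{The main theorem}\label{sec:proof}

\subsection{Nonpositive degrees}

\begin{proof}[Proof of Theorem~\textup{\ref{main}\ref{main-0}} and~\textup{\ref{main-neg}}]
Theorems~\ref{thm:t-structure} and~\ref{thm:heart}\ref{agh} give $\rK_{-1}(\cK_R)=0$. By~\eqref{eq:les}, the map $\rK_0(\Perf(\Lambda_R))\to\rK_0(B_R)$ is onto. By Lemma~\ref{lem:regular}, its source is generated by the classes of the modules $P_o\otimes_{\End(o)}Q$, and $\lambda$ sends such a module to $B\otimes_{\End(o)}Q$. Thus the map
\begin{equation}\label{eq:assembly}
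\rK_n(R)\oplus\bigoplus_{y\in Y}\rK_n(R\otimes E_y)\longrightarrow\rK_n(B_R)
\end{equation}
is surjective for $n=0$. This proves~\ref{main-0}.

For $n<0$, Theorem~\ref{thm:rings}\ref{bass} shows that~\eqref{eq:assembly} is a retract of the corresponding map in degree zero for the Laurent ring $R[t_1^{\pm1},\dots,t_{-n}^{\pm1}]$. That ring is regular noetherian, so~\eqref{eq:assembly} is surjective. Its source vanishes by Theorem~\ref{thm:rings}\ref{regular}, which proves~\ref{main-neg}.
\end{proof}

\subsection{Homotopy invariance}

We now use the results above for both $R$ and $R[t]$. A superscript $\nil$ denotes the full subcategory of complexes that become acyclic when $t$ is inverted. Let $i_*\colon\rD(\Lambda_R)\to\rD(\Lambda_{R[t]})$ be restriction along $t\mapsto0$, and let $i^*$ be its left adjoint. There are natural triangles
\begin{equation}\label{eq:triangles}
M\xrightarrow{\ t\ }M\longrightarrow i_*i^*M
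\qquad\text{and}\qquad
N[1]\longrightarrow i^*i_*N\longrightarrow N .
\end{equation}
Both $i_*$ and $i^*$ preserve perfect complexes and commute with $\lambda$.

\begin{lemma}\label{lem:devissage}
The functors
\[
i_*\colon\Perf(\Lambda_R)\to\Perf^{\nil}(\Lambda_{R[t]})
\qquad\text{and}\qquad
i_*\colon\cK_R\to\cK^{\nil}_{R[t]}
\]
induce isomorphisms on $\rK_n$ for all $n\geq0$.
\end{lemma}

\begin{proof}
Write $i_*\colon\cC\to\cC'$ for either functor. The truncations of $\tau$ preserve the property of having $t$-power torsion cohomology. So by Theorem~\ref{thm:t-structure}, $\tau$ restricts to bounded t-structures on $\cC$ and $\cC'$, and $i_*$ is t-exact. We compare the hearts.

For $N,N'\in\cC^\heartsuit$, the second triangle in~\eqref{eq:triangles} gives
\[
\Hom(i_*N,i_*N')=\Hom(i^*i_*N,N')=\Hom(N,N').
\]
If $M\in(\cC')^\heartsuit$ is killed by $t$, then the first triangle gives
\[
M\cong{}^\tau\rH^0(i_*i^*M)\cong i_*\big({}^\tau\rH^0(i^*M)\big),
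\]
and ${}^\tau\rH^0(i^*M)\in\cC^\heartsuit$. Hence $i_*$ identifies $\cC^\heartsuit$ with the full subcategory of $(\cC')^\heartsuit$ consisting of the objects killed by $t$. This subcategory is closed under subobjects, quotients and finite sums.

Every $M\in(\cC')^\heartsuit$ is a bounded complex whose cohomology is killed by a power of $t$. So $t$ acts nilpotently on $M$, and the images of the powers of $t$ form a finite filtration of $M$ with factors killed by $t$. The lemma follows from Quillen's d\'evissage theorem~\cite[\S5, Theorem~4]{Quillen} and Theorem~\ref{thm:heart}\ref{barwick}.
\end{proof}

\begin{lemma}\label{lem:nil-sequence}
There is a long exact sequence
\[
\cdots\to\rK_n(\cK^{\nil}_{R[t]})\to\rK_n(\Perf^{\nil}(\Lambda_{R[t]}))\to\rK_n(\Perf^{\nil}(B_R[t]))\to\rK_{n-1}(\cK^{\nil}_{R[t]})\to\cdots,
\]
and $i_*$ induces a morphism to it from~\eqref{eq:les}.
\end{lemma}

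\begin{proof}
The categories $\rD^{\nil}(\Lambda_{R[t]})$ and $\rD^{\nil}(B_R[t])$ are compactly generated by the objects $i_*(R\otimes P_o)$ and $i_*B_R$, respectively, and their compact objects are the perfect complexes in them. The functors $\lambda$ and $\rho$ restrict to an adjunction between these categories, with $\rho$ fully faithful. By Theorem~\ref{thm:localization}, it suffices to show that the compact objects $i_*K_\sigma$ generate $\rD^{\nil}(\Lambda_{R[t]})\cap\ker\lambda$.

Let $M$ be an object of this category that is right orthogonal to the shifts of all $i_*K_\sigma$. Since $i_*K_\sigma$ is the cone of $t$ on $K_\sigma\otimes\kk[t]$, the cone of $t\colon M\to M$ is right orthogonal to the shifts of all $K_\sigma\otimes\kk[t]$. By Proposition~\ref{prop:localization}\ref{loc-ker} for $R[t]$, this cone lies in the image of $\rho$. It also lies in $\ker\lambda$, so it is zero. Thus $t$ acts invertibly on the $t$-power torsion cohomology of $M$, and $M=0$.
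\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main}\ref{main-reg}}]
Lemmas~\ref{lem:devissage} and~\ref{lem:nil-sequence} and the five lemma show that
\[
i_*\colon\rK_n(B_R)\to\rK_n(\Perf^{\nil}(B_R[t]))
\]
is an isomorphism for $n\geq1$. By Theorem~\ref{thm:rings}\ref{nil}, we get $\NK_n(B_R)=0$ for $n\geq2$.

This holds for every regular noetherian $R$, in particular for the Laurent rings over $R$. So Theorem~\ref{thm:rings}\ref{bass} gives $\NK_n(B_R)=0$ for all $n\in\bZ$. This is the case $m=1$, and the general case follows by replacing $R$ with $R[t_1,\dots,t_{m-1}]$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Graded algebras}

A graded algebra $B=\bigoplus_{n\geq0}B_n$ is \emph{connected} if $B_0=\kk$. We do not assume that it is finitely generated.

\begin{theorem}\label{thm:graded}
Let $B$ be a connected graded algebra of global dimension at most two, and let $R$ be a regular noetherian $\kk$-algebra. Then $\rK_n(R)\to\rK_n(R\otimes B)$ is an isomorphism for all $n\in\bZ$. In particular, all finitely generated projective $B$-modules, graded or not, are stably free.
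\end{theorem}

\begin{proof}
Choose a minimal homogeneous presentation $B=F/I$, so that the $f_y$ form a basis of $I/(F_+I+IF_+)$. It is well known that this presentation is aspherical (compare~\cite{Anick}), and we recall why. In the exact sequence of graded left $B$-modules
\[
0\to I/IF_+\to F_+/IF_+\to B\to\kk\to0,
\]
the two middle terms are free. So $I/IF_+$ is projective, and hence free on the $f_y$. This says that $\mu\otimes_B\kk$ is an isomorphism. Since $I$ is a free right $F$-module, $\mu$ is a map between nonnegatively graded free right $B$-modules. Therefore $\mu$ is an isomorphism.

By Theorem~\ref{main}\ref{main-reg}, the evaluations $B_R[t]\to B_R$ at $t=0$ and at $t=1$ induce the same map on K-theory. Compose them with the homomorphism $B_R\to B_R[t]$ that sends an element $b$ of degree $n$ to $bt^n$. We find that the identity of $B_R$ and the composite $B_R\to R\to B_R$ induce the same map, which proves the theorem.
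\end{proof}

\subsection{Relations without overlaps}

Well-order $X$, and order words first by length and then lexicographically. Let $w_y$ be the leading word of $f_y$. We say that the relations have \emph{no overlaps} if $w_y$ is never a subword of $w_{y'}$ for $y\neq y'$, and no nonempty proper suffix of any $w_y$ is a prefix of any $w_{y'}$.

\begin{corollary}\label{cor:overlaps}
If the relations have no overlaps, then the corresponding plain presentation is aspherical. In particular, finitely generated projective $B$-modules are stably free.
\end{corollary}

\begin{proof}
Call a word \emph{normal} if it contains no $w_y$. By the diamond lemma~\cite{Bergman}, the normal words form a basis of $B$. As there are no overlaps, every other word factors uniquely as $aw_yb$ with $a$ normal. Hence the elements $af_yb$ with $a$ normal form a basis of $I$. So $I=\bigoplus_{a,y}af_yF$ and $I/I^2=\bigoplus_{a,y}af_yB$, where each summand is free of rank one as a right module. Thus $\mu$ is an isomorphism.
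\end{proof}

The algebra~\eqref{eq:noncoherent} has leading words $zy$ and $zx$ for a suitable order. So it has global dimension at most two, and its K-theory is that of $\kk$ by Theorem~\ref{thm:graded}.

\subsection{One-relator algebras}

Let $f\in F\setminus\kk$, and put $I=FfF$ and $B=F/I$. We use two known results. First, the eigenring $E(f)$ is finite-dimensional, and it is a division algebra if $f$ is irreducible~\cite[Chapters~3 and~4]{Cohn}. Second, by the main theorem of Dicks~\cite{Dicks}, an analogue of Lyndon's identity theorem, multiplication induces an isomorphism
\begin{equation}\label{eq:dicks}
(Ff/If)\otimes_{E(f)}B\xrightarrow{\ \sim\ }I/I^2 .
\end{equation}

\begin{theorem}\label{thm:one-relator}
Assume that $E(f)$ is separable. Then $\rK_0(B)$ is generated by the classes of the modules $Be$, where $e$ runs over the images in $B$ of the idempotents of $E(f)$. Moreover, $\rK_n(B)=0$ for $n<0$, and $\rK_n(B)\cong\rK_n(B[t_1,\dots,t_m])$ for all $n$ and $m$.

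In particular, if $\kk$ is perfect and $f$ is irreducible, then every finitely generated projective $B$-module is stably free.
\end{theorem}

\begin{proof}
By~\eqref{eq:dicks}, the pair $(f,E(f))$ defines an aspherical presentation, so Theorem~\ref{main} applies. If $\kk$ is perfect and $f$ is irreducible, then $E(f)$ is a separable division algebra, and its only nonzero idempotent is $1$.
\end{proof}

\begin{example}\label{ex:limits}
Theorem~\ref{thm:one-relator} cannot be improved in the following two directions.
\begin{enumerate}
\item Stably free modules need not be free. The Weyl algebra, defined by $xy-yx-1$, has nonfree projective left ideals in characteristic zero.
\item The positive K-groups need not be those of $\kk$. The element $xyx-1$ is irreducible, and $\kk\langle x,y\rangle/(xyx-1)\cong\kk[x^{\pm1}]$ has $\rK_1\cong\kk^\times\oplus\bZ$.
\end{enumerate}
\end{example}

\subsection{Obstructions to asphericity}

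Recall that a ring $B$ is \emph{stably finite} if $B^n\cong B^n\oplus P$ implies $P=0$.

\begin{corollary}
A stably finite algebra with a plain aspherical presentation has no idempotents other than $0$ and $1$.
\end{corollary}

\begin{proof}
We may assume that $B\neq0$. By Theorem~\ref{main}, every finitely generated projective module $P$ satisfies $P\oplus B^a\cong B^b$ for some $a$ and $b$. By stable finiteness, the rank $b-a$ is well defined, and it is positive when $P\neq0$. For an idempotent $e$, the ranks of $Be$ and $B(1-e)$ add up to $1$. So one of these modules is zero.
\end{proof}

\begin{corollary}\label{cor:curves}
Let $B$ be a commutative domain with $\Pic(B)\neq0$. Then $B$ has no aspherical presentation. This applies to the coordinate ring of every smooth connected affine curve of positive genus over an algebraically closed field.
\end{corollary}

\begin{proof}
Suppose that there is such a presentation. Every idempotent of $E_y$ maps to $0$ or $1$ in $B$, so $\rK_0(B)$ is generated by $[B]$ by Theorem~\ref{main}. Taking determinants gives $\Pic(B)=0$, a contradiction. For a curve as in the statement, $\Pic(B)$ is a quotient of the group of points of the Jacobian by a finitely generated subgroup, and so it is nonzero.
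\end{proof}

\end{document}
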